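\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Cohomological bend-and-break]{Cohomological bend-and-break and stability for free rational curves}
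\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a smooth complex Fano threefold containing no plane with normal bundle $\OO(-2)$, the space of sufficiently free rational curves has the integral homology of the space of continuous spheres, in a range of degrees tending to infinity with the class. This applies to 99 of the 105 families, including all those of Picard rank one. The same holds in every dimension under two explicit hypotheses. The main new ingredient, valid on every Fano manifold, is a Lefschetz theorem which forces families of curves to break at prescribed points. The stable homology is identified using a recent theorem of Beraldo.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Das and Howe \cite{DH} showed that the homology of the space of smooth hypersurface sections of a smooth projective variety stabilizes, as Vakil and Wood had conjectured \cite{VW}. That space is a discriminant complement in a vector space, and its homology can be reached by inclusion-exclusion. Behind much of the subject lies the nonlinear problem, in which the vector space is replaced by the space of rational curves on a Fano variety $X$. Point counts are then governed by Manin's conjecture. The work of Segal \cite{Seg} and Cohen--Jones--Segal \cite{CJS} suggests the topological counterpart: algebraic spheres should have the homology of continuous spheres in a range that grows with their class. We prove this for all but six families of Fano threefolds, and in every dimension under two explicit hypotheses.

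Some curves have to be discarded. On a cubic threefold, the covers of the six lines through a general point give extra components in every degree \cite[Example 1.1.5]{Ber}. Following Peyre \cite{Pey}, we discard the curves that are not free enough. A map $f:\PP^1\to X$ is \emph{$k$-free} if every summand of $f^*T_X$ has degree at least $k$. Given $\beta\in H_2(X,\ZZ)$, a finite set $I\subset\PP^1$ and $\bx=(x_z)\in X^I$, let
\[ M^k_\beta(\bx)\subset\Top_\beta(\bx) \]
be the spaces of $k$-free algebraic maps and of continuous maps of class $\beta$ with $f(z)=x_z$ for $z\in I$. A statement holds for \emph{deep} $\beta$ if it holds whenever $D\cdot\beta$ exceeds some fixed bound for all nonzero effective divisors $D$. In Picard rank one this means that the degree is large.

\begin{maintheorem}\label{thm.A}
Let $X$ be a smooth complex Fano threefold containing no $\PP^2$ with normal bundle $\OO(-2)$. For all $i$ and $\ell$ there is a $k_0$ such that, for each $k\geq k_0$ and deep $\beta$, the map
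\[ H_j(M^k_\beta(\bx),\ZZ)\longrightarrow H_j(\Top_\beta(\bx),\ZZ) \]
is an isomorphism for all $j\leq i$, all $I$ with $|I|\leq\ell$, and all $\bx\in X^I$.
\end{maintheorem}

The hypothesis excludes six families, all of Picard rank two or three \cite[\S2.2]{BLRT}. In particular the theorem applies to every smooth quartic threefold. When $|I|=1$, the right side is the homology of a component of $\Omega^2X$. Thus $H_1$ stabilizes to $\pi_3(X)$, and the stable rational homology is free graded-commutative on the groups $\pi_{j+2}(X)\otimes\mathbb{Q}$, placed in degrees $j\geq1$.

Comparisons in a fixed class were known for targets with much symmetry, such as Grassmannians \cite{Kir}, flag varieties \cite{BHMM} and toric varieties \cite{Gue}. The circle method treats affine hypersurfaces of very low degree \cite{BS}, and inclusion-exclusion treats certain classes on del Pezzo surfaces of degree five and four \cite{DT,DLTT}. For Fano threefolds, the components were classified in \cite{BLRT,BJ}. Beraldo \cite{Ber} recently proved that, for every rationally connected $X$, the space of based curves becomes equivalent to $\Omega^2X$ after infinitely many stabilizations. His theorem concerns only the colimit. Our task is to show that the colimit is reached at a finite stage.

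\subsection{Fano varieties of any dimension}
Let $n=\dim X$, and measure degrees of curves against $-K_X$. Consider the following hypotheses.
\begin{enumerate}
\item[(H1)] For each $e\geq1$, the pairs of points joined by a chain of rational curves of total degree $e$ form a subset of $X\times X$ of dimension less than $n+e$.
\item[(H2)] If $Y$ is smooth and projective and $Y\to X$ is surjective and generically finite of degree greater than one, then $K_{Y/X}$ has positive Iitaka dimension.
\end{enumerate}
The first need only be checked for $e\leq n-2$ (see \S\ref{ss.threefolds}). The second says that $X$ has no adjoint rigid $a$-covers, in the terminology of \cite{BLRT}. Freeness does not detect such covers \cite{Saw}. Both hypotheses allow accumulating subvarieties and Zariski dense exceptional sets, such as those formed by the lines and conics on a quartic threefold.

\begin{maintheorem}\label{thm.B}
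The conclusion of Theorem \ref{thm.A} holds for every smooth complex Fano variety satisfying \textup{(H1)} and \textup{(H2)}.
\end{maintheorem}

\begin{remark}
We do not treat the six remaining families, make the range explicit, or work in positive characteristic. In particular we do not deduce point counts. The preprint \cite{Ber} is used only in \S\ref{ss.limit}, to identify the limit. The stability theorem itself, Theorem \ref{thm.stability}, is independent of it.
\end{remark}

\subsection{Cohomological bend-and-break}
Pulling back divisors embeds the space of based curves in an affine space of effective zero-cycles. Acquiring a bubble through a prescribed general point is then a linear condition. One would like the Lefschetz theorem to say that the low-degree homology is carried by curves with such bubbles. However, the projective Lefschetz theorem also sees the hyperplane at infinity, where limits can collapse onto accumulating subvarieties. We show that infinity contributes nothing in low degrees (Theorem \ref{thm.lefschetz}). The proof constructs a vector field that pinches the desired bubbles and barely moves the rest of the curve. It uses neither (H1) nor (H2).

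Under (H1), most of the resulting bubbles are free curves, so low-degree homology is generated by attaching free curves. Under (H2), free curves of one kind can be traded for those of any other, up to nilpotent operators. Stability follows.

\begin{remark}
The plan of first generating homology by stabilization maps and then comparing these maps comes from work on Hurwitz spaces \cite{EVW,LL}. Our vector field is in the spirit of Malgrange's condition at infinity and of Mostowski's Lipschitz stratifications \cite{Mos}. Proposition \ref{prop.freeness} uses the Grauert--M\"ulich argument, as does \cite{LRT}. Proposition \ref{prop.absorb} is a variant of the grafting constructions of Taubes, Donaldson and Gournay; see \cite{Gou,DGX,Ber}.
\end{remark}

\subsection{Outline}
In \S\ref{s.prelim} we fix conventions and define the stabilization maps. In \S\ref{s.codim} we study families of small codimension, and show that the choice of $k$ is immaterial. We prove the Lefschetz theorem in \S\ref{s.lefschetz} and deduce generation by free bubbles in \S\ref{s.teeth}. In \S\ref{s.relations} we establish relations among the stabilization maps. Theorems \ref{thm.A} and \ref{thm.B} are proved in \S\ref{s.stability}.

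\section{Preliminaries}\label{s.prelim}

\subsection{Conventions}
Throughout, $X$ is a smooth complex Fano variety of dimension $n$. Homology has coefficients in a field $\FF$. No bound will depend on $\FF$, so the integral statements follow.

Embed $X\subset\PP^h$ by $H=-e_0K_X$, with $e_0\geq2$. Fix nonzero effective divisors $D_0,\dots,D_s$ which generate the pseudo-effective cone \cite{BCHM}, such that $D_0,\dots,D_h$ are the coordinate hyperplane sections. Then $\beta$ is deep exactly when all the numbers $d_a=D_a\cdot\beta$ are large.

Fix a countable field of definition for these data. Some of the points $x_z$ are called \emph{generic} if they are algebraically independent over the field generated by this one, by $I$, and by the remaining points. We use the standard deformation theory of \cite[Chapter II]{Kol}. In particular, a curve taking generic values at $j+1$ points of $I$ is $j$-free. A \emph{type} is a connected component of the space of nonconstant free maps $\PP^1\to X$. There are finitely many types of each degree, and evaluation at a point is a submersion from each type to $X$.

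\subsection{Two topological lemmas}

\begin{lemma}\label{lem.perverse}
Let $\KK$ be the derived pushforward of $\FF$ along a locally closed embedding of a smooth $\delta$-dimensional variety in an affine space. Let $L$ be a subspace cut out by $N$ equations. For $j\leq m$, the group $H^j(L,\KK)$ is unchanged on removing from $L$ a closed subvariety of dimension at most $\delta-N-m-2$.
\end{lemma}
\begin{proof}
We have $\KK\in{}^pD^{\geq\delta}$, so $\KK|_L\in{}^pD^{\geq\delta-N}$ by \cite[\S4.1]{BBD}. Hence cohomology supported on the subvariety vanishes in degrees at most $m+1$.
\end{proof}

\begin{lemma}\label{lem.leray}
Consider a commutative cube of manifolds, possibly with corners, all submersive over a manifold $P$. Let $C$ be the total fiber or total cofiber of their chain complexes, and let $C_y$ be the same construction for the fibers over $y\in P$. Suppose $H_j(C_y)=0$ for all $y$ and all $j<i$. Then $H_j(C)=0$ for $j<i$, and $H_i(C)$ is generated by the images of the $H_i(C_y)$, with $y$ in any given dense subset.
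\end{lemma}
\begin{proof}
For a submersion $\pi$, the stalks of $R\pi_!\pi^!\FF$ compute the homology of the fibers. Twisting by the dualizing complex of $P$ and applying $R\Gamma_c$ gives the homology of the total space. This proves the vanishing, and identifies $H_i(C)$ with $H_c^{\dim P}$ of a sheaf with stalks $H_i(C_y)$. That functor is right exact, so the group is generated by sections over small balls. Such a section may be evaluated at any point of the ball.
\end{proof}

\subsection{Trees and stabilization}\label{ss.trees}
A \emph{tree} is an $I$-marked stable map of genus zero and class $(1,\beta)$ to $\PP^1\times X$ which sends the marking $z$ to $(z,x_z)$. Its \emph{main component} maps isomorphically to $\PP^1$, and the other components are \emph{bubbles}.

Let $k\geq|I|$. Trees with $k$-free main component and with free or constant bubbles form a smooth stack with normal crossings boundary. Write $\MM^k_\beta(\bx)$ for its real oriented blow-up, whose points are such trees with a gluing angle at each node. This is a manifold with corners whose interior is $M^k_\beta(\bx)$. We may therefore replace it by any open subset containing the interior.

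Fix a tangent direction at each $z\in I$. The gluing angles transport it to the marking. Let $b$ be a free curve with $b(\infty)=x_z$. Inserting at the marking a constant component, which carries both $b$ and the marking, defines an embedding
\[ [z,b]:\MM^k_\beta(\bx)\longrightarrow\MM^k_{\beta+[b]}(\bx). \]
These \emph{stabilization maps} commute strictly at different markings, and up to homotopy at the same marking.

For generic $x$, let $\Gamma_x$ be the set of connected components of the space of curves with $b(\infty)=x$. Joining two curves at a constant component and smoothing makes $\Gamma_x$ a commutative monoid. If $x_z=x$, the stabilization maps give an action of $\Gamma_x$ on homology.

\section{Families of small codimension}\label{s.codim}

In this section we show that, under (H2), a family of small codimension among very positive curves cannot be special.

\subsection{A zero estimate}

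\begin{lemma}\label{lem.zero}
Let $f$ be free, and let $V\subset H^0(f^*T_X)$ be a subspace of codimension at most $c$ which generates some fiber.
\begin{enumerate}
\item The image of $V\otimes\OO\to f^*T_X$ has colength at most $c$. Every summand of the kernel has degree at least $-c-1$.
\item Suppose $V=T_fZ$ for a general member $f$ of an irreducible family $Z$, and let $\mathcal{I}\neq0$ be an ideal sheaf on $X$. Then
\[ \operatorname{ord}_z(f^{-1}\mathcal{I})\leq(c+1)\operatorname{mult}_{f(z)}\mathcal{I}\quad\text{for all }z. \]
If $\mathcal{I}$ vanishes in codimension at least two, then $f^{-1}\mathcal{I}$ vanishes at no more than $c$ points.
\end{enumerate}
\end{lemma}
\begin{proof}
The image $\mathcal{T}$ is globally generated of rank $n$, so
\[ \deg\mathcal{T}+n=h^0(\mathcal{T})\geq\dim V\geq\deg f+n-c. \]
The kernel has no sections, has rank $\dim V-n$, and has degree at least $-\deg f\geq-(\dim V-n)-c$. This gives (1).

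For (2), a zero $z$ of $f^{-1}\mathcal{I}$ moves with $f$ and has constant order $m$. Differentiating shows that $dG(v)$ vanishes to order at least $m-1$ at $z$, for $G\in\mathcal{I}$ and $v\in V$. By (1), the first derivatives of $G$ vanish along $f$ to order at least $m-1-c$. Repeat with the ideal they generate together with $\mathcal{I}$. After $\operatorname{mult}_{f(z)}\mathcal{I}$ steps we reach the unit ideal.

In the last assertion, $f(z)$ moves in a subvariety of codimension at least two. Each $v(z)$ lies in the span of its tangent space and $f'(z)$. So every such $z$ contributes to the colength of $\mathcal{T}$.
\end{proof}

\subsection{Covers}
We use the following theorem of Hacon and Xu \cite{HX}. Let $(Y,\Delta)$ be a projective klt pair with $\Delta$ big and $\kappa(K_Y+\Delta)\geq0$. Then $|m(K_Y+\Delta)|$ defines the Iitaka fibration for some $m$ depending only on $\dim Y$ and on a finite set of rational numbers containing the coefficients of $\Delta$.

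\begin{lemma}\label{lem.covers}
Assume \textup{(H2)}. For each $c$ there is a $k$ with the following property. Every irreducible family $Z$ of $k$-free curves of codimension at most $c$ is dominant, and its general member does not lift to any given generically finite cover $Y\to X$ of degree greater than one.
\end{lemma}
\begin{proof}
For $j\leq k-c$, a subspace of codimension at most $c$ in $H^0(f^*T_X(-j))$ cannot lie in a proper subbundle. By induction on $j$, the family $Z$ takes generic values at $k-c+1$ general points.

Suppose its members lift to $Y$, which we take smooth and projective. A general lift $C$ is then $(k-c)$-free. Comparing the dimensions of the spaces of deformations on $Y$ and on $X$ gives $K_{Y/X}\cdot C\leq c$.

Let $\Delta$ be $1/e_0$ times the pullback of a general member of $|H|$. By (H2) and \cite{HX}, the system $|mK_{Y/X}|$ contains a pencil, for some $m$ depending only on $X$. The pencil restricts to a rational function on $C$ of degree at most $mc$, which takes generic values at $k-c+1$ points. Hence $k-c\leq2mc$, and this fails for large $k$.
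\end{proof}

\subsection{Independence of $k$}
By a theorem of Ou \cite{Ou}, when $-K_X$ is nef, every torsion-free quotient of $T_X$ has nonnegative degree on every movable class. Its determinant is therefore pseudo-effective \cite{BDPP}.

\begin{proposition}\label{prop.freeness}
Assume \textup{(H2)}. For each $c$ there is a $k_0$ such that, for each $k\geq k_0$ and deep $\beta$, the complement of $M^k_\beta$ in $M^{k_0}_\beta$ has codimension greater than $c$.
\end{proposition}
\begin{proof}
Take $k_0\geq1$ from Lemma \ref{lem.covers}. Suppose that a component $Z$ of the complement has codimension at most $c$, and let $f\in Z$ be general. The bundle $f^*T_X$ has large degree, and its lowest summand has degree less than $k$. So there is a gap larger than $c+1$ between the degrees of two consecutive summands. Let $F$ be the sum of the summands above the lowest such gap, and put $Q=f^*T_X/F$. Then $\deg Q$ is positive and bounded in terms of $k$, $c$ and $n$.

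The subspaces $F_z$ define a rational map from $Z\times\PP^1$ to a Grassmann bundle of $T_X$. Let $\mathcal{N}$ be the kernel in Lemma \ref{lem.zero}(1). The derivative of our map along $\mathcal{N}$ is a homomorphism $\mathcal{N}\to\mathcal{H}om(F,Q)$, and this vanishes for degree reasons. Our map is also invariant under reparametrization. It is thus locally constant on the general fiber of evaluation, so its image is generically finite over $X$. The curves in $Z$ lift to this image, so it is birational to $X$ by Lemma \ref{lem.covers}.

Consequently $Q$ is induced by a torsion-free quotient of $T_X$, say of rank $q$ and determinant $D$. The image of $\bigwedge^qT_X\to\OO(D)$ is $\mathcal{I}(D)$, where $\mathcal{I}$ vanishes in codimension at least two, and
\[ \deg Q=D\cdot\beta-\deg f^{-1}\mathcal{I}. \]
The class $D$ is pseudo-effective, and it is nonzero since $\deg Q>0$. Put $u=D\cdot H^{n-1}\geq1$. The sheaf $\mathcal{I}(D+bH)$ is globally generated for some $b$ depending only on $X$, so the multiplicities of $\mathcal{I}$ are $O(u)$. Lemma \ref{lem.zero}(2) gives $\deg f^{-1}\mathcal{I}=O(u)$, with a constant depending only on $X$ and $c$. But $(D\cdot\beta)/u$ tends to infinity with the depth of $\beta$, uniformly in $D$. This contradicts the bound on $\deg Q$.
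\end{proof}

Prescribing $\ell$ values lowers the codimension by at most $n\ell$. So for each $i$ and $\ell$ there is a $k_0$ such that $M^k_\beta(\bx)\subset M^{k_0}_\beta(\bx)$ is an isomorphism on $H_{\leq i}$, for $k\geq k_0$, deep $\beta$ and $|I|\leq\ell$.

\section{Cohomological bend-and-break}\label{s.lefschetz}

In this section $X$ is any smooth Fano variety. We state the Lefschetz theorem, construct the vector field on which it rests, and then prove it.

\subsection{The statement}
Suppose that $\infty\in I$ and that $x_\infty$ is generic. Let $k\geq|I|$, and put
\[ M=M^k_\beta(\bx),\qquad \delta=\dim M=\deg\beta+n-n|I|. \]
For $f\in M$, let $p_a$ be the monic polynomial with divisor $f^*D_a$. Together with $x_\infty$, the polynomials $p_0,\dots,p_h$ determine $f$. We obtain a locally closed embedding
\[ \rho:M\longrightarrow\A=\prod_a\operatorname{Sym}^{d_a}\CC,\qquad\KK:=R\rho_*\FF. \]
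Let $\overline M$ be the closure of $M$ among trees with no bubble over $\infty$. Then $\rho$ extends to a proper map $\overline M\to\A$.

We will use the following count twice.
\begin{enumerate}
\item[$(*)$] Fix the main component $f$, with $f(\infty)$ generic. If the bubbles whose positions are not prescribed have total degree $e$, the image in $\A$ depends on at most $e/2$ parameters.
\end{enumerate}
Indeed, the image is determined by $f$ and by the positions and classes of the attached subtrees. Curves of degree one are not free, so they sweep out a closed set that does not contain $f(\infty)$. A subtree of degree one therefore has only finitely many possible positions.

Now choose a nonempty set $J\subset I\setminus\{\infty\}$ of \emph{sites} with generic values, and an index $a(z)$ for each site $z$. Let $L\subset\A$ be defined by $p_{a(z)}(z)=0$ for $z\in J$. Since $x_z\notin D_{a(z)}$, any tree over $L$ has a bubble over every site.

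\begin{theorem}\label{thm.lefschetz}
Let $m\geq0$ and $c=|J|+m+2$. Suppose that the curves of class $\beta$ with values $\bx$ which are not $k$-free form a set of dimension at most $\delta-c$. If $\beta$ is deep in terms of $|I|$ and $m$, then
\[ H^j(M)\longrightarrow H^j(L,\KK) \]
is an isomorphism for $j\leq m$.
\end{theorem}

\subsection{Lipschitz motions of roots}
Call a tangent vector to a space of tuples of monic polynomials \emph{$C$-Lipschitz} if, to first order, it moves each root $\zeta$ without splitting it, with velocities satisfying
\[ |\dot\zeta|\leq C,\qquad|\dot\zeta-\dot\zeta'|\leq C|\zeta-\zeta'|. \]
Here $\zeta$ and $\zeta'$ range over the roots of all the polynomials. Finite markings are counted among the roots.

\begin{lemma}\label{lem.lipschitz}
Let $Z$ be a constructible set of tuples of monic polynomials and additional complex coordinates. Let $t$ be a polynomial function with no zero on $Z$. There are a partition of $Z$ into smooth pieces, a stratification of $\overline Z$, and an $\epsilon>0$ with the following property. If a sequence in $Z$ converges to a point $p$ of a stratum $\Sigma$, then along a subsequence there are the following $O(1)$-Lipschitz vectors, tangent to the pieces:
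\begin{enumerate}
\item for each $v\in T_p\Sigma$, vectors converging to $v$, for which the derivatives of $\log t$ also converge;
\item if $t(p)=0$, vectors $w$ with $w(\log t)=1$ and $\|w\|=O(|t|^\epsilon)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose pieces on which the coincidences among the roots are constant. Order the roots by a finite \'etale cover of each piece. Embed the cover in a smooth variety $\widetilde Z$, proper over $\overline Z$, as the complement of a simple normal crossings divisor. The roots are regular functions on $\widetilde Z$. Each nonzero difference of roots, and also $t$, is locally a monomial times a unit. So logarithmic vector fields on $\widetilde Z$ are locally $O(1)$-Lipschitz.

Stratify $\overline Z$, and refine the boundary stratification of each $\widetilde Z$, so that strata submerse onto strata. A subsequence lifts to a sequence converging in some $\widetilde Z$. At the limit, any $v\in T_p\Sigma$ is the image of the value of a logarithmic vector field. This gives (1).

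For (2), take the smallest local coordinate $y$ dividing $t$, and normalize $y\,\partial_y$. We have $|y|=O(|t|^\epsilon)$ if $1/\epsilon$ bounds the total multiplicities of $t$.
\end{proof}

The stratification may be refined freely. The number $\epsilon$ is unchanged when the data are conjugated by an automorphism of $\CC$.

\begin{lemma}\label{lem.disc}
For each $\nu$ there is an $\epsilon>0$ with the following property. Consider a sequence of holomorphic maps $f:\{|z|<4\}\to X$ with $f(0)$ equal to a fixed generic point $x$. Suppose that:
\begin{enumerate}
\item the divisors $f^*D_a$ have total degree at most $\nu$ and lie in $|z|\leq1/4$;
\item writing $q_a$ for their monic polynomials, $f=(q_0:g)$ with $g$ bounded on $|z|\leq3$;
\item $t=q_{a_0}(0)$ tends to zero, for some index $a_0$.
\end{enumerate}
Then along a subsequence there are holomorphic sections $w$ of $f^*T_X$ on $|z|\leq2$, vanishing at $0$, which move $0$ and the roots of the $q_a$ in an $O(1)$-Lipschitz way and satisfy $w(\log t)=1$. Moreover, the variations $\dot q_a$ and the values of $w$ on $1/2\leq|z|\leq2$ are $O(|t|^\epsilon)$.
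\end{lemma}
\begin{proof}
Put $Q=z\prod q_a$, and divide: $g=\bar g+Q^ug_1$. The exponent $u$ will be large in terms of $X$. Both $\bar g$ and $g_1$ are bounded on $|z|\leq2$.

Let $Z$ be the set of all $((q_a),\bar g)$ of the given degrees, with $q_a(0)\neq0$, such that $(q_0:\bar g)$ defines a morphism $\operatorname{Spec}\CC[z]/Q^u\to X$ which sends $0$ to $x$ and pulls $D_a$ back to $(q_a)$. Up to conjugation, only finitely many sets $Z$ occur for a given $\nu$. Lemma \ref{lem.lipschitz}(2) gives Lipschitz vectors $(\dot q_a,\dot{\bar g})$ of size $O(|t|^\epsilon)$, tangent to curves in $Z$, with $\dot t=t$.

Varying $(q_0:\bar g+Q^ug_1)$ with $g_1$ fixed gives a first-order deformation $\dot f$ of $f$ in $\PP^h$. It satisfies the linearized equations of $X$ modulo $Q^{u-1}$. Let $F_\mu$ be equations for the smooth affine variety $X\setminus D_0\subset\CC^h$. Since its conormal sequence splits, there is a projector onto its tangent bundle of the form $\Pi=1-\sum G_\mu\,dF_\mu$, with polynomial vectors $G_\mu$.

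Put $w=\Pi(f)\dot f$. In affine coordinates, $w-\dot f$ is divisible by $Q^{u-b}$, where $b$ depends only on $X$. For large $u$, therefore, $w$ is a holomorphic section of $f^*T_X$ which agrees with $\dot f$ modulo $Q^2$. It has the same effect as $\dot f$ on $f(0)$ and on the $q_a$. On the annulus, $f$ is bounded in the affine chart and $\dot f=O(|t|^\epsilon)$, which gives the last bound.
\end{proof}

\subsection{A vector field at infinity}
For $(\lambda,f)\in\widehat M=\CC^*\times M$, rescale the domain of $f$ so that the markings move to $\lambda z$. We keep the notation $f$ and $p_a$ for the rescaled objects. Put
\[ t_z=p_{a(z)}(\lambda z),\qquad\tau_z=t_z^2/\lambda^{d_{a(z)}},\qquad|\tau|=\max_{z\in J}|\tau_z|. \]
The coordinates $(\lambda,(p_a),(\tau_z))$ embed $\widehat M$ in $\widehat\A=\CC\times\A\times\CC^J$. This embedding is equivariant for an action of $\CC^*$ with positive weights. Let $\widehat L=\{\tau=0\}$ and $\widehat L_0=\widehat L\cap\{\lambda=0\}$. The function
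\[ \mathcal{E}=\int_\CC\bigl(|p_0|^2+\dots+|p_h|^2\bigr)^{-2} \]
is smooth on $\widehat M$, and it tends to infinity when $p_0,\dots,p_h$ acquire a common root.

\begin{proposition}\label{prop.field}
Under the hypotheses of Theorem \ref{thm.lefschetz}, there are an $\epsilon>0$ and a closed subvariety $\Theta\subset\widehat L_0$ of dimension at most $\delta+1-c$ with the following property. Each $p\in\widehat L_0\setminus\Theta$ has a neighborhood $V$ which contains no rescaled curve with values $\bx$ that fails to be $k$-free, and such that $\widehat M\cap V$ carries a smooth vector field $\xi$ with $\xi(\lambda)=0$ and
\begin{equation}\label{eq.field}
\operatorname{Re}\xi(\log t_z)<-\tfrac12,\qquad\|\xi(p_a)\|<|\tau|^{\epsilon/2},\qquad|\xi(\log\mathcal{E})|<|\lambda|^{-1}.
\end{equation}
\end{proposition}
\begin{proof}
Here ``bounded'' means bounded in terms of $X$, $|I|$ and $m$. The implied constants in $O(\cdot)$ may depend on all the data.

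\emph{Step 1: the set $\Theta$.} Form the analogue $Z$ of $\widehat M$ in which $f(\infty)$ varies in $X\setminus\bigcup D_a$. It has dimension $\delta+1+n$ and coordinates $(\lambda,(p_a),f(\infty))$. Stratify $\overline Z$ by Lemma \ref{lem.lipschitz}, with $t=\lambda$. This does not involve the generic point $x_\infty$, so every stratum submerses onto $X$ along the fiber over $x_\infty$. Let $\Theta$ consist of the points of $\widehat L_0$ which lie in a stratum of codimension at least $c$, or are limits of curves that are not $k$-free.

Consider a stratum $\Sigma\subset\{\lambda=0\}$ of codimension less than $c$ which meets the fiber. Its points have main components $f_0$, and these are free because $f_0(\infty)$ is generic. After refining, $e=\deg\beta-\deg f_0$ is constant on $\Sigma$. By $(*)$,
\[ \deg\beta+2n+1-n|I|-c<\dim\Sigma\leq\dim\{f_0\}+e/2\leq\deg\beta+n-e/2. \]
So $e$ is bounded, and so is the codimension of the family $\{f_0\}$. Refine further so that $\Sigma$ submerses onto this family, and so that Lemma \ref{lem.zero}(2) holds for the ideals of the $D_a$ at all of its members. Then the $p_a$ have bounded order of vanishing at $0$ on $\Sigma$.

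The inequalities \eqref{eq.field} are open and convex in $\xi$. By a partition of unity, it suffices to find a vector satisfying them at all late terms of a subsequence of any sequence $(\lambda,f)\to p$. Fix such a sequence, with $p\in\Sigma$ as above.

\emph{Step 2: a frame.} Lemma \ref{lem.lipschitz}(1) extends the vectors of $T_p\Sigma$ to $O(1)$-Lipschitz vectors along the sequence. Subtract from each the multiple of the scaling vector field that makes it kill $\lambda$. We obtain sections of $f^*T_X$ which vanish at all finite markings. Their limits span a subspace of $H^0(f_0^*T_X)$ of bounded codimension which generates the fiber at $\infty$.

By Lemma \ref{lem.zero}(1), we can choose $n$ of these sections, $v_1,\dots,v_n$, whose limiting determinant has bounded order at $0$. View $(v_1\wedge\dots\wedge v_n)^{e_0}$ as a section of $f^*\OO(H)$, that is, as a polynomial $\Delta$. These polynomials converge to a nonzero polynomial of bounded order at $0$. Thus the number of roots of $\Delta\prod p_a$ that tend to $0$ is at most some bounded $\nu$.

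\emph{Step 3: pinching at one site.} Fix $z\in J$. By pigeonhole there is a radius $\varrho$, comparable to $|\lambda|$, such that the annulus about $\lambda z$ with radii $\varrho/4$ and $4\varrho$ contains none of these roots and surrounds no other marking. Rescale the disc it surrounds by $\varrho$. Each $p_a$ is $q_a$ times a unit, and on the disc of radius $3$ the modulus of each unit varies by a factor $O(1)$. Relabel the coordinates so that the largest unit belongs to $p_0$. Then Lemma \ref{lem.disc} applies, with
\[ |t|=O\bigl(|t_z|\,|\lambda|^{-\nu}\bigr)=O\bigl(|\tau|^{1/2}|\lambda|^{d_{a(z)}/2-\nu}\bigr). \]
The exponent $\epsilon$ it provides depends only on $X$ and $\nu$. \emph{This is where depth is used:} for deep $\beta$, the resulting section $w$ satisfies
\[ |w|=O\bigl(|\tau|^{\epsilon/2}|\lambda|^{\nu+n+3}\bigr) \]
on the annulus with radii $\varrho/2$ and $2\varrho$. The same bound holds for the $\dot q_a$.

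\emph{Step 4: extending to the whole curve.} On this annulus, $\dot p_a/p_a=-\sum\dot\zeta/(\,\cdot-\zeta)$ shows that $|v_j|=O(|\lambda|^{-1})$. Also $1/|\Delta|=O(|\lambda|^{-\nu})$ there. Hence
\[ w=\sum_j(h_j^+-h_j^-)v_j, \]
where $h_j^+$ is holomorphic on the inner side, $h_j^-$ is holomorphic on the outer side and vanishes at $\infty$, and both are $O(|\tau|^{\epsilon/2}|\lambda|^3)$. Define
\[ \xi_z=w-\sum_jh_j^+v_j\ \text{ inside},\qquad\xi_z=-\sum_jh_j^-v_j\ \text{ outside}. \]
This is a global section of $f^*T_X$ which vanishes at every marking, so it is tangent to $M$.

If $v$ moves a root $\zeta$ with velocity $\dot\zeta$, then $hv$ moves it with velocity $h(\zeta)\dot\zeta$. By Cauchy's estimates, the correction terms are therefore $O(|\tau|^{\epsilon/2}|\lambda|^2)$-Lipschitz. It follows that $\xi_z$ is $O(1)$-Lipschitz, and that
\[ \xi_z(\log t_z)=1+o(1),\qquad\xi_z(\log t_{z'})=o(1)\ \ (z'\neq z),\qquad\|\xi_z(p_a)\|=o(|\tau|^{\epsilon/2}). \]

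Put $\xi=-\sum_z\xi_z$. The first two inequalities in \eqref{eq.field} hold. For the third, extend the velocities of the roots to a compactly supported $O(1)$-Lipschitz vector field $\eta$ on $\CC$. Then $|\dot p_a+\eta p_a'|=O(|p_a|)$ pointwise. So the integrand $\phi$ of $\mathcal{E}$ satisfies $|\dot\phi+\eta\cdot\nabla\phi|=O(\phi)$, and integration by parts gives $\xi(\log\mathcal{E})=O(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.lefschetz}}
Let $\widehat\KK$ be the pushforward of $\FF$ from $\widehat M$ to $\widehat\A$. Since the weights are positive, $H^j(\widehat M)$ and $H^j(\widehat L,\widehat\KK)$ both equal the stalk at the origin. By Lemma \ref{lem.perverse}, removing $\Theta$ from $\widehat L$ does not change these groups for $j\leq m$.

We claim that removing the rest of $\widehat L_0$ changes nothing. It suffices to check on stalks at $p\in\widehat L_0\setminus\Theta$. So we must compare
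\[ \varinjlim_V H^*(V\cap\widehat M)\qquad\text{with}\qquad\varinjlim_V\varinjlim_\psi H^*\bigl(V\cap\widehat M\cap\{|\tau|<\psi(|\lambda|)\}\bigr), \]
where $V$ runs over neighborhoods of $p$ and $\psi$ over positive continuous functions on $(0,\infty)$.

Along the flow of $\xi$, the coordinate $\lambda$ is constant and each $|\tau_z|$ decays exponentially. The total displacement is $O(|\tau|^{\epsilon/2})$. The function $\mathcal{E}$ stays finite in finite time, so no base point appears. Thus, from a small enough neighborhood $V'\subset V$, the flow is defined for all positive time and stays in $V\cap\widehat M$. It preserves the inequality $|\tau|<\psi(|\lambda|)$, and it achieves that inequality after a time depending continuously on $|\lambda|$. The two colimits are therefore equal.

We have shown that $H^j(\CC^*\times M)\to H^j(\CC^*\times L,\FF\boxtimes\KK)$ is an isomorphism for $j\leq m$. The K\"unneth formula finishes the proof. \qed

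\section{Generation by free bubbles}\label{s.teeth}

From now on we assume (H1) and (H2). We show that, away from a set of large codimension, the trees over $L$ have many free bubbles, and that these can be smoothed independently.

\subsection{The statement}
Fix integers $i$, $\ell$, $N$ and a type $B$. Let $I$ consist of $\ell$ markings with arbitrary values and $r$ markings with generic values. Let $z_0$ be one of the former, let $\sigma\in B$ satisfy $\sigma(\infty)=x_{z_0}$, and write $\sigma$ also for the map $[z_0,\sigma]$. Put
\[ b=i+3+n\ell+\deg\sigma. \]
The generic markings are to include $\infty$ and a set $J$ of sites, with $N+b$ sites for each index $a$.

A tree has a \emph{tooth} at the site $z$ if it has exactly one bubble over $z$, and this bubble has degree at most $n+1$ and positive intersection with $D_{a(z)}$. A tooth passes through $x_z$, so it is free. Replace $\MM_\beta=\MM^k_\beta(\bx)$ by the open subset where each bubble is a tooth or lies over a fixed small disc about $z_0$. For $S\subset J$, let $\TT_{\beta,S}$ be the closed face where there are teeth at all sites of $S$. Let $\TT_\beta$ be the union of these faces over the sets $S$ containing at least $N$ sites of each index.

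\begin{proposition}\label{prop.teeth}
If $r$ is large, then for each $k\geq\ell+r$ and deep $\beta$, the map
\[ H_i(\TT_\beta,\sigma\TT_{\beta-\sigma})\longrightarrow H_i(\MM_\beta,\sigma\MM_{\beta-\sigma}) \]
is surjective. The bounds depend only on $i$, $\ell$, $N$, $B$ and, for $\beta$, on $r$ and $k$.
\end{proposition}

\subsection{A dimension count}

\begin{lemma}\label{lem.count}
Let $r$ be large, let $k'$ be given, and let $\beta$ be deep. There is a closed subset of $L$, of dimension at most $\delta+n\ell-|J|-b$, outside of which every tree in $\overline M$ over $L$ has the following properties:
\begin{enumerate}
\item its bubbles have total degree bounded in terms of $|J|$ and $b$;
\item it has teeth at all but at most $b$ sites;
\item its main component is $k'$-free.
\end{enumerate}
\end{lemma}
\begin{proof}
Drop the $\ell$ arbitrary conditions and let the $r$ generic values vary. Consider an irreducible family of trees of fixed combinatorial type which dominates $X^r$. Let $f$ be the main component, and let $S$ be the set of generic markings that lie on bubbles. For $z\in S$, let $\gamma_z$ be the degree of the subtree over $z$. Let $P_z\subset X\times X$ be the closure of the locus of $(f(z),x_z)$, and let $W_z$ be the closure of its first projection. Let $e$ be the total degree of all other bubbles.

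At a general $f$, the tangent space to the family of main components consists of sections of
\[ \{v\in f^*T_X: v(z)\in T_{f(z)}W_z\text{ for }z\in S\}. \]
These sections generate the fiber at $\infty$, so this bundle has no $H^1$. The family of main components thus has dimension at most $\deg f+n-\sum\codim W_z$. Given $f$, the point $x_z$ has at most $\dim P_z-\dim W_z$ parameters. Now use $(*)$ and fix the generic values again. The image of our family in $\A$ has dimension at most
\[ \delta+n\ell-\frac e2-\sum_{z\in S}c_z,\qquad c_z=\gamma_z+n-\dim P_z. \]

Clearly $c_z\geq\gamma_z-n$. The free curves of degree $\gamma$ through any one point sweep out a set of dimension at most $\gamma-1$. So $c_z\geq1$ if the subtree is irreducible.

If the subtree is reducible, we claim that $c_z\geq2$. Consider the chain joining the main component to the marking. If it is constant, then $c_z=\gamma_z\geq2$, because a side branch passes through $x_z$. Otherwise its last nonconstant link passes through $x_z$ and is free. If this is the only nonconstant link, there is a side branch of positive degree, and the claim follows. If there are others, apply (H1) to the chain that they form to get $\dim P_z\leq n+\gamma_z-2$.

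Discard the families with $e/2+\sum c_z\geq|J|+b$. For the others, (1) holds and $|S|<|J|+b$. Over $L$ we have $J\subset S$. So all but at most $b$ sites have $c_z=1$, and hence carry a single bubble of degree at most $n+1$. Such a bubble meets $D_{a(z)}$: otherwise the attaching point would also lie off $D_{a(z)}$, and $p_{a(z)}(z)$ would be nonzero. This proves (2).

Finally, $f$ takes at least $r-|J|-b$ generic values, and its class is deep by (1). If $f$ is not $k'$-free, Proposition \ref{prop.freeness} places it in a subvariety of codimension greater than $c'$, where $c'$ can be made arbitrarily large by increasing $r$. The image of such a family in $\A$ has dimension at most $\delta+n\ell-c'+n|S|$, so we may discard it too.
\end{proof}

\subsection{Smoothing teeth independently}

\begin{lemma}\label{lem.product}
Let $g\in\overline M$ have teeth at the sites of $S$. Suppose its main component is $k'$-free, with $k'$ large in terms of $k$ and the total degree of its bubbles. Then $\overline M$ has a chart at $g$ of the form $\mathbb{D}^S\times U$, where $\mathbb{D}$ is a disc. The coordinates on $\mathbb{D}^S$ are the smoothing parameters of these teeth, and the smoothing parameters of the other nodes depend only on $U$. All nearby trees have $k$-free main component.
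\end{lemma}
\begin{proof}
Work on a chart of the stack of all trees. Let $\mathcal{C}'$ be obtained from the universal curve by contracting the bubbles of $g$ other than the chosen teeth.

Suppose a subtree of $g$ has been contracted to the point $z$ of the main component $f$. Choose a general hyperplane section $H_z$. Choose also $n$ sections $v_j$ of $T_X(uH_z)$ forming a frame at $f(z)$, where $u$ depends only on $X$. Near $z$, the pullback of $H_z$ is finite and flat over the chart. Let $q$ be the characteristic polynomial of the coordinate of $\PP^1$ on it. The $q^uv_j$ are regular sections of the pullback of $T_X$, and they form a frame on an annulus about $z$.

Glue these frames to the pullback of $T_X$ on the rest of $\mathcal{C}'$, and twist down by the markings. We get a vector bundle $\mathcal{T}$ on $\mathcal{C}'$. Its sections give deformations of the map that fix the marked values. On the main component of $g$, it is $f^*T_X$ twisted down by a divisor of bounded degree. On each tooth, it is a globally generated bundle twisted down by one point. Hence $H^1(\mathcal{T})=0$ on nearby fibers, even after twisting down by $k+1$ further points of the main component. This gives the last assertion.

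Now vary the smoothing parameter of one tooth to first order. The map extends over a Stein neighborhood of that node. Elsewhere the deformation of the domain is trivial. The discrepancy between the two extensions is a \v Cech cocycle with values in $\mathcal{T}$, so it can be corrected. We obtain a holomorphic vector field on the chart which has derivative one on this smoothing parameter and zero on all others. The flows of these fields preserve the locus of irreducible curves, hence $\overline M$, and they give the product decomposition.
\end{proof}

\subsection{Proof of Proposition \ref{prop.teeth}}
Adding a multiple of $z_0$ to each zero-cycle embeds the space $\A$ for $\beta-\sigma$ in the one for $\beta$. This embedding is compatible with $\sigma$ and with $L$. Let $L^\circ$ be the complement in $L$ of the exceptional sets of Lemma \ref{lem.count} for both classes, where $k'$ is as in Lemma \ref{lem.product}. The following holds for each of the two classes.

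Curves with values $\bx$ are $(r-1)$-free. So for large $r$, Proposition \ref{prop.freeness} gives the hypothesis of Theorem \ref{thm.lefschetz} with $m=i+1$. By Lemma \ref{lem.perverse} and the choice of $b$, the map
\[ H^j(\MM)\longrightarrow H^j(L^\circ,\KK) \]
is an isomorphism for $j\leq i+1$. Here $\KK$ is also the pushforward of $\FF$ from $\MM$.

Let $\KK_\TT$ be the pushforward of $\FF$ from $\TT$. To compute either complex we may delete the trees with bubbles near $z_0$, as these lie in boundary faces. In a chart from Lemma \ref{lem.product} at a point over $L^\circ$, both $\MM$ and $\TT$ then deformation retract onto the face where all teeth of $S$ are present. Since $\overline M\to\A$ is proper, $\KK\to\KK_\TT$ is an isomorphism on $L^\circ$.

The displayed isomorphism therefore factors through $H^j(\TT)$, compatibly with $\sigma$ at the level of complexes. By the five lemma, $H^i(\MM_\beta,\sigma\MM_{\beta-\sigma})\to H^i(\TT_\beta,\sigma\TT_{\beta-\sigma})$ is injective. Now dualize. \qed

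\section{Relations among stabilization maps}\label{s.relations}

We prove two kinds of relations. The first moves a bubble from one marking to another. The second converts a large collection of bubbles into one of a prescribed type.

\subsection{Moving bubbles}

\begin{proposition}\label{prop.move}
Let $\mu>2i$, and let $k$ be large in terms of $i$ and $|I|$. For $1\leq j\leq\mu$, let $[z_j,b_j]$ and $[z_j',b_j']$ be stabilization maps with $b_j$ and $b_j'$ of the same type $B_j$. Then
\[ \prod_{j=1}^\mu\bigl([z_j,b_j]-[z_j',b_j']\bigr)=0\quad\text{on }H_i(M^k_\beta(\bx)). \]
\end{proposition}
\begin{proof}
Choose the coordinate so that $\infty\notin I$. For a curve $f$, put
\[ F_j=\{(z,b)\in(\CC\setminus I)\times B_j:b(\infty)=f(z)\}. \]
This is a manifold, submersive over $\CC$. Let $X^\circ$ be a dense Zariski open set over which $B_j\to X$ is a fibration. Then $F_j$ is connected unless $f$ misses $X^\circ$ or has smaller monodromy on the components of the fibers than $X^\circ$ does. In the latter case $f$ lifts to one of finitely many covers of degree greater than one. By Lemma \ref{lem.covers}, all the $F_j$ are connected on an open set $M'\subset M^k_\beta(\bx)$ whose complement has codimension greater than $i$. It suffices to treat classes in $H_i(M')$.

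For $S\subset\{1,\dots,\mu\}$, let $\Conf_S\subset\prod_{j\in S}F_j$ be the locus where the positions $z$ are distinct. These spaces form a cube under the forgetful maps. We claim that the total fiber of their chain complexes has homology only in degrees at least $\mu/2$.

We check the dual statement in cohomology. As in \cite{Tot}, the $q$th direct image of $\FF$ from $\Conf_S$ to the product is a sum of constant sheaves on the diagonals of codimension $q$. This description is compatible with forgetting points. A diagonal of codimension $q$ leaves at least $\mu-2q$ indices unconstrained. In the total cofiber, each of those indices contributes the reduced cohomology of a connected space $F_j$. So the diagonal contributes only in degrees at least $q+\max(0,\mu-2q)\geq\mu/2$.

As $f$ varies, the $\Conf_S$ form a cube of submersions $\widetilde M_S\to M'$. By Lemma \ref{lem.leray}, its total fiber has no homology in degree $i$. Define a map of cubes $M'\times\{0,1\}^S\to\widetilde M_S$ by placing the $j$th point very near $z_j$ or $z_j'$, labeled by a small deformation of $b_j$ or $b_j'$. The distances are chosen continuously in $f$ and are distinct for distinct $j$.

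For $\eta\in H_i(M')$, the class $\eta\otimes([0]-[1])^{\otimes\mu}$ lifts to the total fiber of the source cube. It therefore dies in $\widetilde M_{\{1,\dots,\mu\}}$. Attaching the labels as bubbles sends it to the stated product applied to $\eta$.
\end{proof}

\subsection{Absorbing a given curve}

\begin{proposition}\label{prop.absorb}
Let $x$ be generic. For each index $a$, let $B_a$ be a type with $D_a\cdot B_a>0$. Let $\alpha\in\Gamma_x$ be the sum, over $a$, of all elements of $\Gamma_x$ of type $B_a$. Then for every type $B$, some multiple of $\alpha$ has the form $\sigma_x+\gamma$, with $\sigma_x$ of type $B$ and $\gamma\in\Gamma_x$.
\end{proposition}
\begin{proof}
The class of $\alpha$ is positive on all nonzero effective divisors. Also $\alpha$ is invariant under the monodromy obtained by moving $x$.

\emph{Step 1: a multiple of $\alpha$ is very free.} The irreducible varieties swept out by the curves of $m\alpha$ increase with $m$. Take $m$ so large that they have stabilized, to $V(x)$. At a generic point $y$ of a general curve in $m\alpha$, attach a curve from the corresponding component at $y$. Sliding it back to $x$ shows that the resulting tree belongs to $2m\alpha$. Hence $V(y)\subset V(x)$, and equality holds by dimension.

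So the rational map $x\mapsto V(x)$ contracts these curves. A general free curve avoids its indeterminacy locus. If the map were nonconstant, the pullback of a hyperplane would be a nonzero effective divisor of degree zero on $\alpha$. Thus $V(x)=X$, and a general curve in $m\alpha$ is very free.

\emph{Step 2: evaluation has connected general fibers.} Replace $\alpha$ by a further even multiple, so that its general member is as free as Lemma \ref{lem.covers} requires for $c=n$. Let $W$ be the set of very free curves in $\alpha$, and consider the submersion $W\to X$, $w\mapsto w(0)$.

Its image contains $x$, because $W$ contains double covers. It also meets each divisor not containing $x$. So the complement of the image has codimension at least two. Its general fiber is connected. Otherwise, the translates $z\mapsto w(\,\cdot+z)$ would lift a general $w$ to the finite part of the Stein factorization, contrary to Lemma \ref{lem.covers}.

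Let $\sigma\in B$ be general. Then $\sigma^*W\to\PP^1$ is a surjective submersion. It is a fibration with connected fibers off a finite subset of $\CC^*$. Choose sections near the points of this subset and near $0$, and join them along a graph without cycles. This yields a continuous section over $\CC$, which we may take to be radially constant near $\infty$ in a local trivialization.

Restricting to circles gives loops $s^t:S^1\to W$, continuous in $t\in[0,\infty]$, with $s^t_z(0)=\sigma(tz)$ and with $s^0$ equal to a constant $w$. Approximate them by real-analytic loops, and project real-analytically back to the fibers. We may then assume that they extend holomorphically to a fixed annulus $U_0=\{R^{-2}\leq|z|\leq R^2\}$, where $R>1$.

\emph{Step 3: gluing.} Put $U_-=\{|z|\leq R^{-1}\}$ and $U_+=\{|z|\geq R\}$. Let $\widetilde W$ be the space of all very free curves. Consider triples of maps
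\[ \theta:U_-\to B,\qquad s:U_0\to\widetilde W,\qquad g:U_+\to X\ \text{ with }g(\infty)=x, \]
continuous on these sets and holomorphic inside. They form a Banach manifold \cite{For}. For an integer $u$, impose the equations
\[ \theta_z(tz)=s_z(z^u)\ \text{ on }U_-\cap U_0,\qquad s_z(z^u)=g(z)\ \text{ on }U_0\cap U_+. \]
As $u\to\infty$ they converge, with their derivatives, to $\theta_z(tz)=s_z(0)$ and $s_z(\infty)=g(z)$. The limiting equations have the solutions $(\sigma,s^t,x)$, for $t\in[0,\infty]$.

At these solutions the linearization has a bounded right inverse. Indeed, split a section on either overlap into a part extending over the adjacent disc and a part extending over $U_0$. Freeness of $\sigma$ lifts the part on $U_-$ to a variation of $\theta$, and the part on $U_+$ is a variation of $g$. Very freeness lifts the two parts on $U_0$ to a variation of $s$.

By the implicit function theorem, for large $u$ there is a nearby path of solutions indexed by $t\in[0,\infty]$. We can start it at the solution describing the curve $w(z^u)$, which lies in $u\alpha$. For finite $t$, each solution is a curve through $x$. At $t=\infty$, it is a curve through $x$ with the bubble $\theta_0\in B$ attached at $0$. Sliding this bubble to $x$ gives $u\alpha=\sigma_x+\gamma$.
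\end{proof}

\section{Stability for the space of free curves}\label{s.stability}

We now combine the preceding sections to prove stability. We then identify the limit and verify the hypotheses for threefolds.

\subsection{Homological stability}

\begin{theorem}\label{thm.stability}
Assume \textup{(H1)} and \textup{(H2)}. Fix $i$, $\ell$ and a type $B$. For each sufficiently large $k$ and deep $\beta$, we have
\[ H_j\bigl(\MM^k_\beta(\bx),\sigma\MM^k_{\beta-\sigma}(\bx)\bigr)=0\qquad(j\leq i) \]
whenever $|I|\leq\ell$ and $\sigma$ is a stabilization map of type $B$ at a marking $z_0\in I$.
\end{theorem}
\begin{proof}
We induct on $i$, for all $\ell$ at once. The case $i=-1$ is vacuous. Write $E_\beta(\bx)$ for the group in degree $i$, and put $\mu=2i+1$.

There are finitely many ways to choose types $B_a$ of degree at most $n+1$ with $D_a\cdot B_a>0$. For each choice, Proposition \ref{prop.absorb} gives a finite list of curves of those types through a generic point, whose sum has a summand of type $B$. Call a set of teeth a \emph{group} if its types agree, with multiplicity, with those of one of these lists. By pigeonhole, there is an $N$ such that any set of teeth with $N$ members of each index contains $2\mu$ disjoint groups. Take $r$ from Proposition \ref{prop.teeth}. Take $k$ large enough for Proposition \ref{prop.move} and for the induction hypothesis, both with $\ell+r$ markings.

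Choose $r$ new markings, one of which we call $\infty$. Evaluation at them is a submersion. By induction and Lemma \ref{lem.leray}, $E_\beta(\bx)$ is generated by the images of the groups $E_\beta(\bx')$, where $\bx'$ has generic values at the new markings. By Proposition \ref{prop.teeth}, these are generated by the relative homology of $\TT$.

The open stratum of a face $\TT_S$ submerses onto the space of its teeth and gluing angles. The fibers are spaces $\MM^k_{\beta'}(\by)$. Here $\beta-\beta'$ is bounded, and $\by$ is obtained from $\bx'$ by replacing the value at each site of $S$ by the attaching point of the tooth. By induction and Lemma \ref{lem.leray}, every $\TT_S$ has vanishing relative homology below degree $i$. An intersection of such faces is again such a face. So the Mayer--Vietoris spectral sequence shows that the relative $H_i$ of $\TT$ is generated by that of the faces, and hence by that of the fibers.

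We conclude that $E_\beta(\bx)$ is generated by classes of the following form. Start with a class in $E_{\beta'}(\by)$, apply $\prod_{z\in S}[z,b_z]$, where the teeth $b_z$ contain $2\mu$ disjoint groups, and forget the new markings. It remains to show that this product is zero on $E_{\beta'}(\by)$.

The stabilization maps generate a commutative ring of operators on $\bigoplus_\gamma H_{\leq i}(M^k_\gamma(\by))$. Let $\mathfrak{J}$ be the ideal generated by differences of maps of the same type. Then $\mathfrak{J}^\mu=0$ by Proposition \ref{prop.move}. Modulo $\mathfrak{J}$, we may move the teeth of a group $G$ to the marking $\infty$, whose value is generic, and replace them by the corresponding list. So
\[ \prod_{z\in G}[z,b_z]\equiv[\infty,\sigma_{x_\infty}]\,[\infty,\gamma]\equiv\sigma\cdot[\infty,\gamma]\pmod{\mathfrak{J}}. \]
The product over $\mu$ groups is therefore a multiple of $\sigma$, and it kills both the kernel and the cokernel of $\sigma$.

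The maps at the sites commute strictly with $\sigma$. They thus act on the exact sequence that expresses $E$ as an extension of the kernel of $\sigma$ on $H_{i-1}$ by its cokernel on $H_i$. Hence the product over $2\mu$ groups kills $E$.
\end{proof}

\subsection{The stable homology}\label{ss.limit}
Let $w$ be a free curve with $w(\infty)=x_z$. We can also attach $w$ at the marking $z$ and move the marking to $w(0)$. This changes the prescribed value.

\begin{corollary}\label{cor.move}
For $w$ of a fixed type, large $k$ and deep $\beta$, this operation is an isomorphism on $H_{\leq i}$.
\end{corollary}
\begin{proof}
Attach $w$ and then its reverse. The two copies are joined at $w(0)$. Sliding the junction to $w(\infty)$ deforms the composite into two stabilization maps, which are isomorphisms by Theorem \ref{thm.stability}. The same holds for the composite in the other order.
\end{proof}

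Beraldo's theorem \cite[Theorem 1.3.1]{Ber} states the following. Let $X$ be smooth, projective and rationally connected, and let $x\in X$ be very general. There is a very free curve $\gamma$ with $\gamma(0)=\gamma(\infty)=x$ such that the inclusion of all based algebraic spheres in all based continuous spheres becomes a weak equivalence on the mapping telescopes for attaching $\gamma$ at the base point. On continuous spheres, attaching $\gamma$ is already a homotopy equivalence.

\begin{proof}[Proof of Theorem \ref{thm.B}]
By the remark following Proposition \ref{prop.freeness}, we may take $k$ as large as we like. We may also increase $i$ at will.

First take one marking, with very general value $x$. Attaching $k$ copies of $\gamma$ to a free curve and smoothing gives a $k$-free curve, and this holds in compact families. So the telescope of the spaces $M^k_{\beta+j\gamma}(x)$ has the same homology as Beraldo's. For deep $\beta$, all of its maps are isomorphisms on $H_{\leq i}$ by Corollary \ref{cor.move}. This proves the theorem in this case.

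Next consider the submersion $M^k_\beta\to X^I$, for any $I$. Every point of $X$ lies on a very free curve \cite[IV.3]{Kol}. So $X$ is covered by finitely many balls $U$, each with a family of very free curves for which $w(\infty)$ is fixed and $w(0)$ runs through $U$. Attaching these curves maps a product family to the given one over each product of balls. By Corollary \ref{cor.move}, this map is a fiberwise isomorphism on $H_{\leq i}$.

The homology of the fibers is therefore locally constant in these degrees, and it is constant because $X$ is simply connected. By Lemma \ref{lem.leray}, the same groups compute the homology over small balls. We get a Leray spectral sequence in this range, mapping to the Serre spectral sequence of $\Top_\beta\to X^I$.

Now apply Zeeman's comparison theorem \cite{Zee} twice. With $|I|=1$, the result for the fiber over $x$ gives the result for the total space $M^k_\beta$. For arbitrary $I$, the result for the total space gives it for every fiber.
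\end{proof}

\subsection{Threefolds}\label{ss.threefolds}
We first check that (H1) for $e\leq n-2$ implies (H1) for all $e$. Suppose $e\geq n-1$, and suppose a family of chains joins a set of pairs of dimension at least $n+e\geq2n-1$. Then one endpoint is generic, so the link through it is free, say of degree $\gamma$. From any point, such links sweep out a set of dimension at most $\gamma-1$. Removing this link and using induction on $e$ bounds the dimension by $n+e-1$, a contradiction.

\begin{proof}[Proof of Theorem \ref{thm.A}]
Every smooth Fano threefold satisfies (H2), by \cite[Theorem 5.5]{BLRT}. For (H1) we need only consider $e=1$. Curves of degree one are not free, so (H1) can fail only if a surface $Y\subset X$ contains a two-dimensional family of them. On a resolution of $Y$, a general such curve has anticanonical degree at least three. Hence the Fujita invariant of $(Y,-K_X)$ is at least three.

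The surfaces with Fujita invariant greater than one are classified in \cite[Theorem 4.1]{BLRT}. They are ruled surfaces with invariant two, and exceptional divisors of Mori's types E1--E5. The only one with invariant at least three is the E5 divisor, a plane with normal bundle $\OO(-2)$, which we have excluded. So Theorem \ref{thm.B} applies.
\end{proof}

\begin{thebibliography}{BHMM}
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem[Ber]{Ber} D. Beraldo, \emph{Stability for holomorphic spheres in rationally connected varieties}, arXiv:2612.51002.
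\bibitem[BHMM]{BHMM} C. Boyer, J. Hurtubise, B. Mann and R. J. Milgram, \emph{The topology of the space of rational maps into generalized flag manifolds}, Acta Math. 173 (1994).
\bibitem[BJ]{BJ} A. Burke and E. Jovinelly, \emph{Geometric Manin's Conjecture for Fano 3-folds}, arXiv:2209.05517.
\bibitem[BLRT]{BLRT} R. Beheshti, B. Lehmann, E. Riedl and S. Tanimoto, \emph{Moduli spaces of rational curves on Fano threefolds}, Adv. Math. 408 (2022).
\bibitem[BS]{BS} T. Browning and W. Sawin, \emph{A geometric version of the circle method}, Ann. of Math. 191 (2020).
\bibitem[CJS]{CJS} R. Cohen, J. Jones and G. Segal, \emph{Stability for holomorphic spheres and Morse theory}, Contemp. Math. 258 (2000).
\bibitem[DGX]{DGX} Y.-H. Du, B. Guo and S.-Y. Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.
\bibitem[DH]{DH} R. Das and S. Howe, \emph{Cohomological and motivic inclusion-exclusion}, arXiv preprint (2022).
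\bibitem[DLTT]{DLTT} R. Das, B. Lehmann, S. Tanimoto and P. Tosteson, \emph{Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces}, arXiv:2506.17071.
\bibitem[DT]{DT} R. Das and P. Tosteson, \emph{Homology of spaces of curves on blowups}, arXiv:2405.12968.
\bibitem[EVW]{EVW} J. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).
\bibitem[For]{For} F. Forstneri\v{c}, \emph{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. 11 (2007).
\bibitem[Gou]{Gou} A. Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. 22 (2012).
\bibitem[Gue]{Gue} M. Guest, \emph{The topology of the space of rational curves on a toric variety}, Acta Math. 174 (1995).
\bibitem[HX]{HX} C. Hacon and C. Xu, \emph{Boundedness of log Calabi--Yau pairs of Fano type}, Math. Res. Lett. 22 (2015).
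\bibitem[Kir]{Kir} F. Kirwan, \emph{On spaces of maps from Riemann surfaces to Grassmannians and applications to the cohomology of moduli of vector bundles}, Ark. Mat. 24 (1986).
\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[LL]{LL} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, preprint (2025).
\bibitem[LRT]{LRT} B. Lehmann, E. Riedl and S. Tanimoto, \emph{Non-free curves on Fano varieties}, arXiv:2304.05438.
\bibitem[Mos]{Mos} T. Mostowski, \emph{Lipschitz equisingularity}, Dissertationes Math. 243 (1985).
\bibitem[Ou]{Ou} W. Ou, \emph{On generic nefness of tangent sheaves}, Math. Z. 304 (2023).
\bibitem[Pey]{Pey} E. Peyre, \emph{Libert\'e et accumulation}, Doc. Math. 22 (2017).
\bibitem[Saw]{Saw} W. Sawin, \emph{Freeness alone is insufficient for Manin--Peyre}, arXiv preprint (2020).
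\bibitem[Seg]{Seg} G. Segal, \emph{The topology of spaces of rational functions}, Acta Math. 143 (1979).
\bibitem[Tot]{Tot} B. Totaro, \emph{Configuration spaces of algebraic varieties}, Topology 35 (1996).
\bibitem[VW]{VW} R. Vakil and M. M. Wood, \emph{Discriminants in the Grothendieck ring}, Duke Math. J. 164 (2015).
\bibitem[Zee]{Zee} E. C. Zeeman, \emph{A proof of the comparison theorem for spectral sequences}, Proc. Cambridge Philos. Soc. 53 (1957).
\end{thebibliography}

\end{document}
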